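\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Zrat}{Z^{\mathrm{rat}}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{question}[lemma]{Question}

\title{The Rational Lift of the Kontsevich Integral\\
Detects the Orientation of Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We show that the rational lift of the Kontsevich integral, due to Kricker and
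Garoufalidis, distinguishes some knots from their inverses. This happens for
every number of loops from three on. At three loops it happens in every
S-equivalence class whose Alexander polynomial has three multiplicatively
independent roots. The proof takes residues at these roots. As a consequence,
the three-loop term of the lift is not determined by the terms of the
Kontsevich integral with at most three loops.
\end{abstract}

\section{Introduction}

This note deals with connected trivalent graphs whose edges carry rational
functions, and with the knot invariant that takes its values in such graphs.
Knots are oriented and lie in $S^3$. The inverse $-K$ of a knot $K$ is obtained
by reversing its orientation.

The starting point is a problem about Vassiliev invariants. By the work of
Kontsevich and Bar-Natan (\cite{Ko}, \cite{BN}), the primitive rational
Vassiliev invariants are described by the spaces $B^u$ of connected
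tri-/univalent graphs with $u$ legs, modulo the relations (AS) and (IHX).
Inverting a knot multiplies the $B^u$-part of its Kontsevich integral $Z$ by
$(-1)^u$. So $Z$ can tell a knot from its inverse if and only if $B^u\neq0$ for
some odd $u$. Whether this is the case is Question 1.1 of Kneissler's paper
\cite{Kn1}. Quantum invariants of simple Lie algebras cannot do it \cite{Ku1}.
Graphs with an odd number of legs vanish up to degree twelve \cite{Kn2}. They
vanish in all degrees if they have at most three loops (Moskovich and Ohtsuki
\cite{MO}) or four loops (Kuperberg \cite{Ku2}).

For a fixed number of loops, the legs in $Z(K)$ can be summed up to rational
functions on the edges, with the Alexander polynomial as denominator. This was
conjectured by Rozansky and proved by Kricker \cite{Kr}. Garoufalidis and
Kricker \cite{GK} showed that the resulting combination of labelled trivalent
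graphs is a knot invariant in its own right. It is called the \emph{rational
lift} $\Zrat$ of the Kontsevich integral, and its terms are invariants of
finite type for the null move of Garoufalidis and Rozansky \cite{GR}.

One gets back from $\Zrat$ to $Z$ by the hair map, which expands the labels
into legs. Patureau-Mirand \cite{PM} found an element with many loops in the
kernel of this map, using a zero divisor of Vogel's algebra $\Lambda$. As
remarked in \cite{GT}, this leaves open whether the two invariants carry the
same information about knots. So the orientation problem has to be posed
separately for the lift.

\begin{question}\label{quest}
Is there a knot $K$ with $\Zrat(K)\neq\Zrat(-K)$?
\end{question}

We show that the answer is yes, already at three loops, where $Z$ is known to
be blind to orientation. We do \emph{not} decide whether $B^u=0$ for all odd
$u$, so the question for Vassiliev invariants stays open. If all these spaces
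vanish, then our examples are pairs of knots that are distinguished by $\Zrat$
and by no rational Vassiliev invariant.

The hair map expands the labels at $t=1$. We look at their poles instead. An
iterated residue at roots of the Alexander polynomial turns a labelled graph
into a graph whose edges carry vectors of $\Z^g$, with a conservation law at
the vertices. Every weight system on graphs of this kind yields a knot
invariant, and no sum over all conserved assignments has to converge. This
admits weight systems that are not available for $B^u$, such as the one
belonging to the Lie algebra of divergence-free vector fields on the
three-torus. Some of them are odd.

The connection with knots is made by the splitting formula for $\Zrat$ of
Garoufalidis and Kricker \cite{GK}, in the version proved by Moussard
\cite{Mo}.

\section{Results}

A \emph{graph} is a finite connected trivalent multigraph with a cyclic order
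of the three half-edges at every vertex. The other half of the edge containing
a half-edge $h$ is denoted by $\bar h$. The \emph{number of loops} is the first
Betti number $g\geq2$. There are then $2g-2$ vertices and $3g-3$ edges.

The relation (AS) says that reversing one cyclic order changes the sign. To
state (IHX), let $\Gamma(a,b;c,d)$ be a graph with two distinct vertices
ordered as $(a,b,h)$ and $(\bar h,c,d)$. We call $\{h,\bar h\}$ its
\emph{central edge}. Reattaching the half-edges $a,b,c$ gives the other two
terms of
\begin{equation}
\Gamma(a,b;c,d)+\Gamma(b,c;a,d)+\Gamma(c,a;b,d)\;=\;0. \tag{IHX}
\end{equation}

\begin{definition}\label{defA}
A \emph{beaded diagram} is a graph in which every edge $e$ is directed and
carries a \emph{bead} $f_e\in\Q(t)$. Let $A_g$ be the $\Q$-vector space spanned
by the isomorphism classes of beaded diagrams with $g$ loops, modulo the
following relations:
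\begin{itemize}
\item (AS), and (IHX) whenever the central edge has bead $1$;
\item linearity in each bead;
\item reversing an edge and replacing its bead $f(t)$ by $f(t^{-1})$ has no
effect;
\item multiplying the three beads at a vertex by $t$ has no effect, if the
three edges point away from that vertex.
\end{itemize}
Replacing $t$ by $t^{-1}$ in all beads defines an involution $D\mapsto\bar D$
of $A_g$.
\end{definition}

We write $z_g(K)\in A_g$ for the part of $\Zrat(K)$ that consists of connected
diagrams with $g$ loops. As in \cite{Mo}, all of $\Q(t)$ is allowed for the
beads. In \cite{GK} the beads come from a subring. The corresponding space of
diagrams maps to $A_g$, so elements that differ in $A_g$ differ there as well.

\begin{theorem}\label{theo1}
For every $g\geq3$ there is a knot $K$, S-equivalent to its inverse, such that
\[
z_h(K)=z_h(-K)\quad\text{for } h<g,\qquad\text{and}\qquad z_g(K)\neq z_g(-K).
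\]
\end{theorem}

Recall that two knots are S-equivalent if and only if their Blanchfield forms
are isometric. So the abelian invariants do not see the orientation of these
knots. Both graphs with two loops have a symmetry that reverses all cycles, and
$\bar D=D$ throughout $A_2$. This is why the theorem starts at $g=3$. A
specific knot for $g=3$ is described in Remark \ref{remex}.

The phenomenon is not tied to special knots. For $\alpha\in(\C^*)^g$ and
$m\in\Z^g$ put $\alpha^m=\alpha_1^{m_1}\cdots\alpha_g^{m_g}$. We call
$\alpha_1,\dots,\alpha_g$ \emph{independent} if $\alpha^m=1$ only for $m=0$.

\begin{theorem}\label{theo2}
Let $g\geq3$, and let $K_0$ be any knot whose Alexander polynomial has $g$
independent roots. Then infinitely many knots $K$ that are S-equivalent to
$K_0$ satisfy $z_g(K)\neq z_g(-K)$.
\end{theorem}

\begin{remark}
The hypothesis holds whenever the Alexander polynomial has degree $2n\geq2g$
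and the largest possible Galois group, which is the group of signed
permutations of the $n$ pairs of reciprocal roots. Indeed, the multiplicative
relations among the roots span an invariant subspace of the irreducible
representation $\Q^n$. If this subspace were nonzero, all roots would be roots
of unity and the Galois group would be abelian.
\end{remark}

Let $A_g^{\mathrm{loc}}$ be defined like $A_g$, using only beads that are
regular at $t=1$. The \emph{hair map} $A_g^{\mathrm{loc}}\to\prod_uB^u$
substitutes $t=e^x$ in each bead and replaces $x^n$ by $n$ legs attached to the
left side of the edge.

\begin{corollary}\label{coro}
\leavevmode
\begin{itemize}
\item[a)] The hair map is not injective on $A_3^{\mathrm{loc}}$. Explicitly,
let $D$ be the tetrahedron with beads $\frac1{t-2}$, $\frac1{2t-3}$,
$\frac1{4t-5}$ on the edges of one triangle and bead $1$ on the other edges.
Then $D-\bar D$ is a nonzero element of the kernel.
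\item[b)] There are two S-equivalent knots with different values of $z_3$ whose
Kontsevich integrals have the same connected terms with at most three loops.
\end{itemize}
\end{corollary}

By \cite{Ku2}, the four-loop terms of the two knots in b) agree as well. All of
these statements come from comparing $A_g$ with a second space of graphs.

\begin{definition}
A \emph{marking} of a graph $\Gamma$ with $g$ loops assigns to each half-edge
$h$ a \emph{momentum} $p_h\in\Z^g$. We require that $p_{\bar h}=-p_h$, that the
three momenta at each vertex add up to zero, and that the momenta generate
$\Z^g$. A marking is \emph{standard} if each of the unit vectors
$\varepsilon_1,\dots,\varepsilon_g$ occurs as a momentum. Put
\[
M_g\;:=\;\Q\langle\text{ marked graphs with $g$ loops }\rangle\;/\;
\text{(AS), (IHX), graphs with a bridge}.
\]
In (IHX), the momenta off the central edge are the same in all three terms. The
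class of a marked graph is written $[\Gamma,p]$, and $\iota$ denotes the
involution $[\Gamma,p]\mapsto[\Gamma,-p]$.
\end{definition}

\begin{theorem}[Residue theorem]\label{theo3}
For independent $\alpha_1,\dots,\alpha_g$ there is a $\Q$-linear map
$\rho_\alpha\colon A_g\to M_g\otimes\C$ with the following properties.
\begin{itemize}
\item[a)] $\rho_\alpha(\bar D)=\iota\,\rho_\alpha(D)$ for all $D\in A_g$.
\item[b)] Suppose that the $\alpha_i$ are roots of the Alexander polynomial of
$K_0$. Then every $[\Gamma,p]$ with standard marking is a complex linear
combination of elements $\rho_\alpha\big(z_g(K)-z_g(K_0)\big)$, where $K$ is
S-equivalent to $K_0$.
\end{itemize}
\end{theorem}

In $M_g$ the analogue of Kneissler's question can be answered completely.

\begin{theorem}\label{theo4}
For every $g\geq3$ there is a graph $\Gamma$ with a standard marking $p$ such
that $[\Gamma,p]\neq[\Gamma,-p]$ in $M_g$.
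\end{theorem}

\section{The residue map}

We first collect some facts about markings. For a directed edge $e$ we write
$p_e$ for the momentum of its initial half. The $g$ coordinates
$p^1,\dots,p^g$ of a marking are integer flows on $\Gamma$, and they form a
basis of $H_1(\Gamma;\Z)$. Equivalently, a marking is an isomorphism
$H^1(\Gamma;\Z)\to\Z^g$. Hence $p_e=0$ if and only if $e$ is a bridge.

If $g$ edges have linearly independent momenta, then the remaining edges
contain no cycle. They therefore form a spanning tree, and the $g$ momenta
determine the marking. Conversely, giving the momenta
$\varepsilon_1,\dots,\varepsilon_g$ to the edges outside a spanning tree
defines a standard marking.

Let $R$ be the ring of fractions $P/Q$, where $P\in\C[[y_1,\dots,y_g]]$ and $Q$
is a product of nonzero linear forms. It embeds in the field
$\C((y_1))\cdots((y_g))$ of iterated Laurent series, and the embedding commutes
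with partial derivatives. For $F\in R$ let $\Res F$ be the coefficient of
$(y_1\cdots y_g)^{-1}$. Then $\Res$ vanishes on all partial derivatives.

Fix independent numbers $\alpha_1,\dots,\alpha_g$. Let $D$ be a beaded diagram
whose graph $\Gamma$ has no bridge. It will be convenient to allow beads in
$\C(t)$ here. For a marking $p$ of $\Gamma$ put
\[
F_{D,p}(y)\;:=\;\prod_e f_e\big(\alpha^{p_e}\exp(p_e\cdot y)\big).
\]
We call $e$ \emph{polar} if $\alpha^{p_e}$ is a pole of $f_e$. The factor
belonging to a polar edge is a power series divided by a power of
$p_e\cdot y$, and the other factors are power series. In particular
$F_{D,p}\in R$. The first part of the following lemma is a familiar property of
iterated residues, see \cite{BV}.

\begin{lemma}\label{lemres}
\leavevmode
\begin{itemize}
\item[a)] If the momenta of the polar edges do not span $\Q^g$, then
$\Res F_{D,p}=0$.
\item[b)] For fixed $D$, only finitely many markings satisfy
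$\Res F_{D,p}\neq0$.
\end{itemize}
\end{lemma}

\begin{proof}
a) Choose $v\neq0$ orthogonal to the momenta of all polar edges. Then
$F_{D,p}=P/Q$ with $\partial_vQ=0$. There is a power series $P'$ with
$\partial_vP'=P$, so $F_{D,p}=\partial_v(P'/Q)$.

b) By a), such a marking has $g$ polar edges with linearly independent momenta,
and it is determined by these momenta. Each bead has finitely many poles, and
$m\mapsto\alpha^m$ is injective. So there are finitely many choices for the
edges and for their momenta.
\end{proof}

We may therefore define
\begin{equation}\label{defrho}
\rho_\alpha(D)\;:=\;\sum_p\big(\Res F_{D,p}\big)\,[\Gamma,p]
\;\in\;M_g\otimes\C,
\end{equation}
where $p$ runs through all markings of $\Gamma$. If $\Gamma$ has a bridge we
put $\rho_\alpha(D)=0$.

\begin{proposition}\label{propwell}
The map $\rho_\alpha$ is well defined on $A_g$, and
$\rho_\alpha(\bar D)=\iota\,\rho_\alpha(D)$.
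\end{proposition}

\begin{proof}
Formula (\ref{defrho}) depends only on the isomorphism class of $D$. It is
linear in each bead and respects (AS). Reversing an edge replaces $p_e$ by
$-p_e$, which is compensated by the change from $f_e(t)$ to $f_e(t^{-1})$. The
last relation of Definition \ref{defA} leaves $F_{D,p}$ unchanged, because the
momenta at a vertex add up to zero.

Now consider the three diagrams of an (IHX) relation, with graphs
$\Gamma_1,\Gamma_2,\Gamma_3$. A marking of any of them is given by the momenta
off the central edge, and the only condition coming from the two central
vertices is $p_a+p_b+p_c+p_d=0$. This identifies the markings of the three
graphs.

If a non-central edge is a bridge in one of the graphs, then its momentum
vanishes. It is then a bridge in all three, and all three values of
$\rho_\alpha$ are zero. Otherwise let $F_p$ be the product of the factors of
the non-central edges. The central bead is $1$, so the $i$-th diagram is mapped
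to $\sum_p(\Res F_p)[\Gamma_i,p]$. This is also true when the central edge of
$\Gamma_i$ is a bridge, since then $[\Gamma_i,p]=0$. The sum over $i$ vanishes
by (IHX) in $M_g$.

The last assertion follows from $F_{\bar D,p}=F_{D,-p}$.
\end{proof}

Only one kind of diagram will have to be evaluated.

\begin{lemma}\label{lemeval}
Let $D$ have bead $1$ on all edges of a spanning tree, and beads
$f_1,\dots,f_g\in\C(t)$ on the remaining edges $e_1,\dots,e_g$.
\begin{itemize}
\item[a)] $\rho_\alpha(D)$ depends only on the classes of the $f_i$ in
$\C(t)/\C[t^{\pm1}]$.
\item[b)] If $f_i=\alpha_i/(t-\alpha_i)$ for all $i$, then
$\rho_\alpha(D)=[\Gamma,p]$, where $p$ is the marking with
$p_{e_i}=\varepsilon_i$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $\Gamma$ has no bridge. By Lemma \ref{lemres} a), a marking
contributes to (\ref{defrho}) only if all of $e_1,\dots,e_g$ are polar. This
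cannot happen if one of the $f_i$ is a Laurent polynomial, which proves a). In
the situation of b) it forces $\alpha^{p_{e_i}}=\alpha_i$, that is,
$p_{e_i}=\varepsilon_i$. For this marking $F_{D,p}=\prod_i(e^{y_i}-1)^{-1}$,
and the residue is $1$.
\end{proof}

\section{Odd weight systems on $M_g$}

We construct two linear maps $\mu$ and $\nu$ on $M_g$ that satisfy
\[
\mu\circ\iota=(-1)^g\mu\qquad\text{and}\qquad\nu\circ\iota=(-1)^{g-1}\nu .
\]
For each $g$, one of them is odd.

\subsection{An odd number of loops}

The first map uses Kontsevich's observation that cyclic orders at the vertices
can be traded for an ordering of the edges together with an orientation of the
space of cycles, see \cite{CV}. We need a form of this correspondence in which
the signs of (IHX) are visible.

For a vertex $v$ with cyclic order $(a,b,c)$ let
\[
U_v\;:=\;\{(u_a,u_b,u_c)\in\Q^3\mid u_a+u_b+u_c=0\},
\]
oriented by the coordinates $(u_a,u_b)$. This orientation depends only on the
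cyclic order, and it changes when the order is reversed. The summands have even
dimension, so $U:=\bigoplus_vU_v$ is an oriented space of dimension $4g-4$.

Let $E$ be the set of edges. Define $\sigma\colon U\to\Q^E$ by
$\sigma(u)_e=u_h+u_{\bar h}$ for $e=\{h,\bar h\}$. The kernel of $\sigma$ is the
space of flows on $\Gamma$. So the image has dimension $3g-4$, and it is the
hyperplane of vectors with coordinate sum zero.

A marking provides a basis $p^1,\dots,p^g$ of the kernel. Extend it to a
positive basis $p^1,\dots,p^g,u^1,\dots,u^{3g-4}$ of $U$. We orient $\Q^E$ by
the basis
\[
\sigma(u^1),\;\dots,\;\sigma(u^{3g-4}),\;(1,\dots,1).
\]
This orientation does not depend on the extension. Number the edges so that
$e_1,\dots,e_{3g-3}$ is a positive basis of $\Q^E$, and put
\[
\mu(\Gamma,p)\;:=\;p_{e_1}^2\wedge\dots\wedge p_{e_{3g-3}}^2
\;\in\;{\textstyle\bigwedge^{3g-3}}\,\mathrm{Sym}^2\,\Q^g .
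\]
The squares $p_e^2\in\mathrm{Sym}^2\,\Q^g$ do not depend on the directions of
the edges.

\begin{proposition}\label{propmu}
The map $\mu$ is well defined on $M_g$ and satisfies
$\mu\circ\iota=(-1)^g\mu$. If $\Gamma$ is $3$-edge-connected, then
$\mu(\Gamma,p)\neq0$ for every marking $p$.
\end{proposition}

\begin{proof}
A bridge has momentum zero, so $\mu$ vanishes on graphs with a bridge.
Reversing a cyclic order changes the orientation of $U$ and hence that of
$\Q^E$. This gives (AS). Replacing $p$ by $-p$ fixes all squares and multiplies
the orientation of $\ker\sigma$ by $(-1)^g$.

For $\Gamma(a,b;c,d)$, the numbers $(u_a,u_b,u_c,u_d)$ are positive coordinates
on the sum of the two central summands of $U$. We use these four numbers to
identify the spaces $U$ of the three graphs in (IHX). A cyclic permutation of
$a,b,c$ is even, so the three orientations agree.

The three maps $\sigma$ also agree, since the component of the central edge is
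$-(u_a+u_b+u_c+u_d)$ in each case. So do the bases $p^1,\dots,p^g$ of their
kernels. Hence one numbering of the edges serves for all three graphs, and the
three wedge products differ only in the central factor. The sum of the three
central factors is
\[
(p_a+p_b)^2+(p_b+p_c)^2+(p_c+p_a)^2\;=\;p_a^2+p_b^2+p_c^2+p_d^2 .
\]
Each square on the right is one of the other factors. So the three wedge
products add up to zero.

Finally let $\Gamma$ be $3$-edge-connected, and let $e$ be an edge. By Menger's
theorem there are two cycles whose only common edge is $e$. The unit flows
around them have the form $h\mapsto\varphi(p_h)$ and $h\mapsto\psi(p_h)$, with
linear forms $\varphi,\psi$ on $\Q^g$. The linear form on
$\mathrm{Sym}^2\,\Q^g$ given by $w^2\mapsto\varphi(w)\psi(w)$ is nonzero on
$p_e^2$ and vanishes on the squares belonging to all other edges. Thus the
$3g-3$ squares are linearly independent.
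\end{proof}

\subsection{An even number of loops}

The second map comes from the Lie algebra of divergence-free vector fields in
dimension three, with Arnold's helicity \cite{Ar} as invariant form. In physics
it is known as the kinematic algebra of Chern--Simons theory \cite{BJ}. We
verify the required properties directly.

Fix a homomorphism $\lambda\colon\Z^g\to\Q^3$ and write $k_h=\lambda(p_h)$. Let
$\epsilon_{ijl}$ be the alternating tensor on $\Q^3$. For $k\in\Q^3$ let $L(k)$
be the skew-symmetric matrix with entries $L(k)_{ij}=\sum_l\epsilon_{ijl}k_l$.
Put
\[
\nu(\Gamma,p)\;:=\;\sum_{(i_h)}\;
\prod_{\text{vertices }(a,b,c)}\epsilon_{i_ai_bi_c}
\prod_{\text{edges }\{h,\bar h\}}L(k_h)_{i_hi_{\bar h}},
\]
where an index $i_h\in\{1,2,3\}$ is chosen for each half-edge. Since
$k_{\bar h}=-k_h$, the factor of an edge does not depend on which half is
called $h$.

The \emph{necklace} with $g$ loops is a ring of $g-1$ double edges, in which
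each double edge is joined to the next by a single edge.

\begin{proposition}\label{propnu}
The map $\nu$ is well defined on $M_g$ and satisfies
$\nu\circ\iota=(-1)^{g-1}\nu$. For $g\geq3$ and a suitable $\lambda$, it is
nonzero on the necklace with a standard marking.
\end{proposition}

\begin{proof}
The relation (AS) holds because $\epsilon$ is alternating. Each of the $3g-3$
edge factors is linear in the momentum. This gives the vanishing on graphs with
a bridge, and the sign under $\iota$.

We turn to (IHX). Since $L(k)k=0$, the part of the graph outside the two
central vertices and the central edge contributes a tensor in
$k_a^\perp\otimes k_b^\perp\otimes k_c^\perp\otimes k_d^\perp$. It suffices to
treat a product $v_a\otimes v_b\otimes v_c\otimes v_d$ in this space. Write
$[acd]$ for $\det(v_a,v_c,v_d)$, and so on. The contribution of
$\Gamma(a,b;c,d)$ is
\[
\det\big(v_a\times v_b,\;v_c\times v_d,\;-k_a-k_b\big)
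\;=\;(k_b\cdot v_a)[bcd]-(k_a\cdot v_b)[acd].
\]
In the sum over the cyclic permutations of $a,b,c$, the terms containing $k_a$
are
\[
(k_a\cdot v_c)[abd]-(k_a\cdot v_b)[acd]\;=\;(k_a\cdot v_d)[abc].
\]
Here we used $k_a\cdot v_a=0$ and the identity
$[bcd]v_a-[acd]v_b+[abd]v_c-[abc]v_d=0$, which holds for any four vectors of
$\Q^3$. So the whole sum equals
\[
\big((k_a+k_b+k_c)\cdot v_d\big)[abc]\;=\;-(k_d\cdot v_d)[abc]\;=\;0 .
\]

Now give the momentum $\varepsilon_g$ to the single edges of the necklace, all
directed the same way round. For $i<g$ give the momentum $\varepsilon_i$ to one
edge of the $i$-th double edge. Put $k=\lambda(\varepsilon_g)$ and
$l_i=\lambda(\varepsilon_i)$.

At one end of the $i$-th double edge, its two half-edges carry the vectors
$l=l_i$ and $l'$, where $l+l'=\pm k$. The adjacent single edges feed vectors
$v,w\in k^\perp$ into it. From $L(v)L(l)=l\,v^T-(v\cdot l)\,\mathrm{Id}$ we see
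that the double edge contributes, up to sign,
\[
\tr\big(L(v)L(l')L(w)L(l)\big)
\;=\;(v\cdot l)(w\cdot l')+(v\cdot l')(w\cdot l)
\;=\;-2\,(v\cdot l_i)(w\cdot l_i).
\]
Multiplying around the ring, with indices taken modulo $g-1$, we obtain
\[
\nu(\text{necklace},p)\;=\;\pm\,2^{g-1}\prod_{i=1}^{g-1}\det(l_i,l_{i+1},k).
\]
For $g\geq3$ this is nonzero if we take $k=(0,0,1)$ and $l_i=(1,i,0)$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{theo4}]
For odd $g$ let $\Gamma$ be the M\"obius ladder with $g-1$ rungs. This is a
cycle of length $2g-2$ with an additional edge between each pair of opposite
vertices. For $g=3$ it is the tetrahedron. It is $3$-edge-connected, so
Proposition \ref{propmu} gives $\mu(\Gamma,-p)=-\mu(\Gamma,p)\neq0$ for every
marking $p$. For even $g$ take the necklace and apply Proposition
\ref{propnu} in the same way.
\end{proof}

\section{Surgery along trees}

\subsection{The splitting formula}

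Let $K_0$ be a knot, $X$ its complement and $\tilde X$ the infinite cyclic
cover of $X$. Put $H=H_1(\tilde X;\Z)$. The orientation of $K_0$ selects a
generator $t$ of the group of deck transformations. The space $H\otimes\C$ has
finite dimension, and the eigenvalues of $t$ on it are the roots of the
Alexander polynomial.

Two disjoint oriented null-homologous curves in $X$, with chosen lifts to
$\tilde X$, have an \emph{equivariant linking number} $\lk\in\Q(t)$. Modulo
Laurent polynomials it depends only on the classes of the lifts in $H$, and it
defines the Blanchfield form \cite{Bl}. We use its $\C$-bilinear extension
\[
\beta\colon\;(H\otimes\C)\times(H\otimes\C)\;\longrightarrow\;
\C(t)/\C[t^{\pm1}].
\]
This form is nondegenerate and satisfies
\begin{equation}\label{sesqui}
\beta(ta,b)\;=\;t\,\beta(a,b)\;=\;\beta(a,t^{-1}b).
\end{equation}
Inverting $K_0$ replaces $t$ by $t^{-1}$ in all equivariant linking numbers.

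A \emph{Y-graph} consists of three framed circles, the \emph{leaves}, which are
joined by three edges to a central vertex. For surgery along Y-graphs we refer
to \cite{GGP} and \cite{Ha}. Let $G=G_1\cup\dots\cup G_n$ be a disjoint union
of Y-graphs in $X$ with null-homologous leaves. For $I\subset\{1,\dots,n\}$,
surgery along the $G_i$ with $i\in I$ turns $K_0$ into a knot $K_I$ in an
integral homology sphere. We need three known facts.

\begin{itemize}
\item[(Y1)] Suppose that a $0$-framed leaf of $G_i$ bounds a disc whose
interior misses the Y-graphs. Then $G_i$ may be omitted without changing the
surgered manifold. If the disc also misses the knot, then the surgered knot is
unchanged as well (\cite[Lemma 2.2]{GGP}).

\item[(Y2)] Each $K_I$ is S-equivalent to $K_0$ (\cite[Lemma 1.3]{GR}).

\item[(Y3)] Choose a lift of each $G_i$ to $\tilde X$. For each partition of
the $3n$ leaves into pairs, form a possibly disconnected beaded diagram as
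follows. It has one vertex for each $G_i$. For each pair $\{\ell,\ell'\}$ it
has an edge from $\ell$ to $\ell'$ with bead $\lk(\ell,\ell')$. Let
$\langle G\rangle$ be the sum of all these diagrams. Then
\[
\sum_I(-1)^{|I|}\,\Zrat(K_I)\;=\;\langle G\rangle\;+\;
\text{diagrams with more than $n$ vertices}.
\]
\end{itemize}

Statement (Y3) is Theorem 1.1 of \cite{Mo} in the case of Y-graphs. The factor
$\frac12$ that appears there is absent because we count unordered pairs. Other
orientation conventions would change $\langle G\rangle$ by a sign depending
only on $n$, or by $t\mapsto t^{-1}$. Neither change affects the arguments
below.

\subsection{Realising marked graphs by knots}

Let $T$ be a tree with $2g$ numbered legs and $2g-2$ cyclically ordered
trivalent vertices. Given $x_1,\dots,x_{2g}\in H\otimes\C$, join the legs of $T$
in pairs in all possible ways. On an edge running from leg $i$ to leg $j$, put
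a bead that represents $\beta(x_i,x_j)$. Let
\[
\Phi_T(x_1,\dots,x_{2g})\;\in\;M_g\otimes\C
\]
be the sum of the values of $\rho_\alpha$ on the resulting diagrams. By Lemma
\ref{lemeval} a), it does not depend on the representatives. So $\Phi_T$ is a
$\C$-multilinear map.

\begin{lemma}\label{lemknot}
For all $x_1,\dots,x_{2g}\in H$ there is a knot $K$ in $S^3$, S-equivalent to
$K_0$, such that $z_h(K)=z_h(K_0)$ and $z_h(-K)=z_h(-K_0)$ for $h<g$, and
\begin{align*}
\rho_\alpha\big(z_g(K)-z_g(K_0)\big)&\;=\;\Phi_T(x_1,\dots,x_{2g}),\\
\rho_\alpha\big(z_g(-K)-z_g(-K_0)\big)&\;=\;\iota\,\Phi_T(x_1,\dots,x_{2g}).
\end{align*}
\end{lemma}

\begin{proof}
Choose a ball in $X$ and a lift of it to $\tilde X$. Inside the ball place
$n=2g-2$ Y-graphs, one for each trivalent vertex of $T$. For each inner edge of
$T$, let the two corresponding leaves form a small $0$-framed Hopf link with
linking number $1$. Let the remaining leaves $\ell_1,\dots,\ell_{2g}$ be small
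$0$-framed unknots, bounding discs that meet nothing else.

Now push fingers of the $\ell_i$ across $K_0$. We do this along arcs that avoid
the Y-graphs and the discs of the Hopf links. Each such move is an isotopy of
the union of the Y-graphs in $S^3$. In $\pi_1X$ it multiplies the class of
$\ell_i$ by a conjugate of a meridian or of its inverse, and any conjugate can
be obtained. These conjugates generate $\pi_1X$. Hence we can arrange that each
$\ell_i$ lies in the commutator subgroup $\pi_1\tilde X$ and represents $x_i$.
Call the resulting union of Y-graphs $G$, and let $K$ be the result of surgery
along all of $G$.

Let $I$ be a nonempty proper subset of the trivalent vertices of $T$. Some
vertex in $I$ has a trivalent neighbour outside $I$. The corresponding leaf has
lost its partner in a Hopf link, so its Y-graph may be omitted by (Y1). By
induction, $K_I=K_0$.

If we forget the knot, then $G$ is isotopic to the configuration we started
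with. So (Y1) allows us to omit the Y-graph containing $\ell_1$, and then all
the others as before. Thus $K$ is a knot in $S^3$. It is S-equivalent to $K_0$
by (Y2).

Since $n$ is even, the left side of (Y3) is $\Zrat(K)-\Zrat(K_0)$. A leaf in
one of the Hopf links has equivariant linking number $1$ with its partner and
$0$ with all other leaves. So $\langle G\rangle$ is the sum of all ways of
joining the legs of $T$ in pairs, with beads $\lk(\ell_i,\ell_j)$. All these
diagrams are connected and have $g$ loops. This proves the assertions about
$K$.

The same surgery turns $-K_0$ into $-K$, and the equivariant linking numbers
change by $t\mapsto t^{-1}$. Hence $z_h(-K)=z_h(-K_0)$ for $h<g$, and
$z_g(-K)-z_g(-K_0)=\overline{\langle G\rangle}$. It remains to apply
Proposition \ref{propwell}.
\end{proof}

\begin{lemma}\label{lemeigen}
Suppose that the independent numbers $\alpha_1,\dots,\alpha_g$ are roots of the
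Alexander polynomial of $K_0$. Let $p$ be a standard marking of $\Gamma$. Then
there are a tree $T$ and elements $a_i,b_i\in H\otimes\C$ with
\[
\Phi_T(a_1,b_1,\dots,a_g,b_g)\;=\;[\Gamma,p].
\]
\end{lemma}

\begin{proof}
Choose directed edges $e_i$ with momenta $\varepsilon_i$ and cut them. The
result is a tree $T$. We give the numbers $2i-1$ and $2i$ to the initial and
the final half of $e_i$.

For $\gamma\in\C^*$ let $H_\gamma\subset H\otimes\C$ be the generalised
eigenspace of $t$. If $a\in H_\gamma$ and $b\in H_\delta$, then by
(\ref{sesqui}) the element $\beta(a,b)$ is annihilated by a power of $t-\gamma$
and by a power of $t^{-1}-\delta$. So it vanishes unless $\gamma\delta=1$.

Let $a_i$ be an eigenvector of $t$ with eigenvalue $\alpha_i$. Since $\beta$ is
nondegenerate, there is a $b_i\in H_{1/\alpha_i}$ with $\beta(a_i,b_i)\neq0$.
This value is annihilated by $t-\alpha_i$. After rescaling $b_i$ we thus have
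\[
\beta(a_i,b_i)\;=\;\frac{\alpha_i}{t-\alpha_i}.
\]

By independence, the $2g$ numbers $\alpha_i^{\pm1}$ are distinct. So among the
chosen vectors, $a_i$ pairs nontrivially only with $b_i$, and $b_i$ only with
$a_i$. Therefore only one way of joining the legs contributes to $\Phi_T$,
namely the one that restores $\Gamma$. By Lemma \ref{lemeval} b), its
contribution is $[\Gamma,p]$.
\end{proof}

\subsection{Knots that differ from their inverses}

\begin{proof}[\bf Proof of Theorem \ref{theo3}]
Part a) is Proposition \ref{propwell}. For b), Lemma \ref{lemeigen} and
multilinearity show that $[\Gamma,p]$ is a complex linear combination of values
of $\Phi_T$ on $H^{2g}$. By Lemma \ref{lemknot}, these values have the required
form.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{theo2}]
Let $\alpha_1,\dots,\alpha_g$ be independent roots. Take $[\Gamma,p]$ from
Theorem \ref{theo4} and $T$ from Lemma \ref{lemeigen}. The multilinear map
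$(1-\iota)\Phi_T$ is not zero. So there are $x_1,\dots,x_{2g}\in H$ with
\[
w\;:=\;(1-\iota)\,\Phi_T(x_1,\dots,x_{2g})\;\neq\;0 .
\]
For $m\in\Z$ let $K^{(m)}$ be a knot given by Lemma \ref{lemknot} for the
classes $mx_1,x_2,\dots,x_{2g}$. Then
\begin{equation}\label{family}
\rho_\alpha\big(z_g(K^{(m)})-z_g(-K^{(m)})\big)
\;=\;\rho_\alpha\big(z_g(K_0)-z_g(-K_0)\big)+m\,w .
\end{equation}
These values are pairwise different, so the knots $K^{(m)}$ are pairwise
different. At most one of the values is zero.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{theo1}]
For a prime $q$ let $J_q$ be the pretzel knot $P(1-2q,\,2q-1,\,1-2q)$. It is
invertible, because its first and last parameters agree. Its standard Seifert
surface of genus one has the Seifert matrix
\[
V\;=\;\begin{pmatrix}0&q\\ q-1&0\end{pmatrix}.
\]
So $q/(q-1)$ is a root of its Alexander polynomial. These roots are independent
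for distinct primes, since in a relation among them the largest prime with
nonzero exponent could not cancel.

Let $K_0$ be the connected sum of the $J_q$ over the first $g$ primes. It is
invertible and satisfies the hypothesis of Theorem \ref{theo2}. Let $K$ be the
knot $K^{(1)}$ of the previous proof. Then $z_g(K)\neq z_g(-K)$ by
(\ref{family}). By Lemma \ref{lemknot} we have $z_h(K)=z_h(K_0)=z_h(-K)$ for
$h<g$. Both $K$ and $-K$ are S-equivalent to $K_0=-K_0$.
\end{proof}

\begin{remark}\label{remex}
For $g=3$ all choices can be made explicit. We have
\[
K_0\;=\;P(-3,3,-3)\;\#\;P(-5,5,-5)\;\#\;P(-9,9,-9),
\qquad\alpha=\Big(2,\;\frac32,\;\frac54\Big).
\]
View the Seifert surface of the $i$-th summand as a disc with two bands, whose
cores form the basis used for $V$. The presentation matrix $tV-V^T$ is
antidiagonal. So the meridians $a_i,b_i$ of the two bands, suitably ordered,
are eigenvectors of $t$ with eigenvalues $\alpha_i$ and $\alpha_i^{-1}$.

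Let $T$ be the tree in which one vertex is joined to three further trivalent
vertices, and let these carry the leaves $(b_1,a_2)$, $(b_2,a_3)$ and
$(b_3,a_1)$. Joining $a_i$ to $b_i$ for each $i$ gives the tetrahedron. As in
Lemma \ref{lemeigen}, the value of $\Phi_T$ is a nonzero multiple of a marked
tetrahedron. So the knot $K$ obtained by surgery along this tree satisfies
$z_3(K)\neq z_3(-K)$.
\end{remark}

\begin{proof}[\bf Proof of Corollary \ref{coro}]
a) The edges outside the triangle form a spanning tree. For
$\alpha=(2,\frac32,\frac54)$, Lemma \ref{lemeval} b) shows that
$\rho_\alpha(D)$ is a nonzero multiple of a marked tetrahedron. By Propositions
\ref{propwell} and \ref{propmu},
\[
\mu\,\rho_\alpha(D-\bar D)\;=\;2\,\mu\,\rho_\alpha(D)\;\neq\;0 .
\]
So $D-\bar D$ is nonzero in $A_3$, and hence in $A_3^{\mathrm{loc}}$. The
substitution $t\mapsto t^{-1}$ corresponds to $x\mapsto-x$. Therefore the image
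of $D-\bar D$ under the hair map consists of three-loop graphs with an odd
number of legs. These vanish by \cite{MO}.

b) Take the knots $K$ and $-K$ of Theorem \ref{theo1} for $g=3$. The connected
parts of $Z(K)$ and $Z(-K)$ differ only in graphs with an odd number of legs.
By \cite{MO}, those with at most three loops vanish.
\end{proof}

\end{document}
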